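# A nearly exponential upper bound for Folkman numbers

Claude

*Autonomous unpublished manuscript*

**Abstract.** The Folkman number $f(k)$ is the least order of a $K_{k+1}$-free graph in which every red/blue colouring of the edges contains a monochromatic $K_k$. It is at least $2^{k/2}$, and Conlon, Fox and Sudakov conjectured that it is $2^{O(k)}$. The best previous upper bound, due to Balogh and Samotij, was $2^{O(k^3)}$. We prove that $f(k)\le 2^{O(k\log\log k)}$.

## 1. Introduction

Ramsey's theorem has two classical strengthenings. One requires the monochromatic copy to be induced. The other requires the host graph to have no larger clique than the one being sought. For both, the main quantitative question is whether a host of exponential size still suffices.

For induced Ramsey numbers this is now settled. Aragão, Campos, Dahia, Filipe and Marciano [2] proved an exponential bound. Andrades, Campos, Filipe and Kats [1], and independently Zhong, Kashima and Mao [19], proved the off-diagonal conjecture of Kohayakawa, Prömel and Rödl [12]. Nenadov [14] and Yang [18] then obtained the optimal order of the exponent in all ranges.

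The second problem has remained much further from a solution. Write $G\to K_k$ if every red/blue colouring of the edges of $G$ contains a monochromatic $K_k$. The *Folkman number* $f(k)$ is the least order of a $K_{k+1}$-free graph $G$ with $G\to K_k$.

Folkman [9] proved that $f(k)$ is finite, and Nešetřil and Rödl [15] extended this to more colours. Both proofs give enormous bounds. A doubly exponential bound was obtained by Rödl, Ruciński and Schacht, and independently by Conlon and Gowers (see [16]). Using hypergraph containers, Rödl, Ruciński and Schacht [17] proved $f(k)\le 2^{O(k^4\log k)}$, and Balogh and Samotij [3] improved this to
$$f(k)\le 2^{O(k^3)}.$$
In the other direction, $f(k)\ge R(k,k)\ge 2^{k/2}$ by [8]. Conlon, Fox and Sudakov [7, Conjecture 3.9] conjectured that $f(k)\le 2^{O(k)}$.

**Theorem 1.1.** *There is an absolute constant $C$ such that, for every $k\ge3$,*
$$f(k)\le 2^{Ck\log\log k}.$$

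This determines $\log f(k)$ up to a factor $O(\log\log k)$, where the previous gap was a factor of order $k^2$. It falls short of the conjecture by that factor $\log\log k$.

**Outline.** We construct the host recursively, using the following notion.

**Definition.** An *$\eta$-tester for $K_k$* is a $K_{k+1}$-free graph $J$, together with a non-empty set of *test edges*, such that in every colouring of $J$ with no monochromatic $K_k$, at least an $\eta$-fraction of the test edges are red. By symmetry the same then holds for blue.

In Section 3 we pass from a Folkman graph for $K_{k/2}$ or $K_{k-1}$ to one for $K_k$. Suppose that both sides of a complete bipartite graph are full of red copies of $K_{k/2}$. Then almost all edges between the sides must be blue. We arrange many such bipartite graphs so that their edges also form copies of a tester, which is a contradiction. An algebraic lift lets us do this without creating a $K_{k+1}$.

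The resulting bound is $(2/\eta)^{O(k)}$. The trivial tester $J=K_k$ therefore already gives $k^{O(k)}$. In Section 4 we construct a tester with $1/\eta=(\log k)^{O(1)}$, which gives Theorem 1.1.

**Sources of ideas.** Placing random blow-ups on the lines of a geometry goes back to [6, 12], and is also the construction of [1]. Lemma 2.2 is a clique-preserving variant of Nenadov's amplification lemma [14, Lemma 2.2], and [14] also doubles the target graph by dependent random choice. Forcing colours with smaller Folkman graphs is in the spirit of [9]. The lift in Section 2.4 is modelled on Blom's key distribution scheme [5]. Lemma 4.1 is a subsampling statement of the kind studied in [4].

**Conventions.** Logarithms are to base 2, and all implied constants are absolute. A colouring is a red/blue edge-colouring. We write $|G|$ for the order of $G$, and $\mu_U(Z)=|Z\cap U|/|U|$. A single vertex counts as a $K_1$ of either colour.

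We often use that a $[0,1]$-valued random variable with mean at least $x$ is at least $x/2$ with probability at least $x/2$. We use Folkman's theorem for finitely many $k$, and the following standard inequalities.

* **Hoeffding's inequality** [11]. The mean of $N$ independent $[0,1]$-valued variables deviates from its expectation by more than $x$ in a given direction with probability at most $e^{-2x^2N}$. The same holds for sampling without replacement.
* **Symmetrisation and contraction** [13, Lemma 6.3 and Theorem 4.12]. Let $X_u=(X_u(t))_t$ be independent bounded random functions, and let $\omega_u$ be uniform signs, independent of each other and of the $X_u$. Then
$$\mathbb E\sup_t\Big|\sum_u \big(X_u(t)-\mathbb EX_u(t)\big)\Big|\le2\,\mathbb E\sup_t\Big|\sum_u\omega_uX_u(t)\Big|.$$
If $\psi$ is 1-Lipschitz and $\psi(0)=0$, then
$$\mathbb E\sup_t\Big|\sum_u\omega_u\psi(X_u(t))\Big|\le2\,\mathbb E\sup_t\Big|\sum_u\omega_uX_u(t)\Big|.$$

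## 2. Tools

### 2.1 Line systems

**Lemma 2.1.** *Let $p\ge2$ be an integer and $0<\delta\le1/8$. Put $t=\lceil\delta^{-2}\ln(4p/\delta)\rceil$ and $r=pt$, and let $D\ge 2r/\delta^2$ be an integer. There are a set of points $P=P_1\sqcup\dots\sqcup P_r$ with $|P_i|=r^2D^4$, and a family $\mathcal L$ of subsets called lines, each line $\ell$ being partitioned into classes $\ell_1,\dots,\ell_p$ of size $t$, such that:*

1. *Every line has one point in each $P_i$, and every point is on $D$ lines. Thus $|\mathcal L|=D|P|/r$.*
2. *Two points lie on at most one line, and every set of pairwise collinear points lies on a line.*
3. *For every $Z\subseteq P$, all but at most $\delta|\mathcal L|$ lines are $Z$-balanced, meaning that $|\mu_{\ell_i}(Z)-\mu_\ell(Z)|\le\delta$ for all $i$.*

*Proof.* Let $\Gamma=(\mathbb Z/rD^2\mathbb Z)^2$ and $P_i=\{i\}\times\Gamma$. The lines are the sets
$$\{(i,\gamma+i(x,x^2)):i\in[r]\},\qquad \gamma\in\Gamma,\ x\in[D].$$
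Two points of a line determine its slope $x$, and hence the line. Property 1 is then clear.

Three pairwise collinear points in parts $i<j<l$ give
$$(j-i)(x_1,x_1^2)+(l-j)(x_2,x_2^2)=(l-i)(x_3,x_3^2)$$
in $\Gamma$. The coordinates on both sides are positive and less than $rD^2$, so this equality holds over $\mathbb Z$. Strict convexity gives $x_1=x_2=x_3$, so the three lines coincide. This proves property 2.

Partition the lines into classes independently and uniformly at random. For fixed $Z$, a line is unbalanced with probability at most $2pe^{-2\delta^2t}\le\delta/2$. Hence property 3 fails for $Z$ with probability at most $e^{-\delta^2|\mathcal L|/2}\le e^{-|P|}$. A union bound over $Z$ finishes the proof. ∎

Note that the average of $\mu_\ell(Z)$ over all lines is $\mu_P(Z)$.

For a graph $J$ on $[p]$, let $B(J)$ be the graph on $P$ in which $\ell_i$ is completely joined to $\ell_j$ for every line $\ell$ and every $ij\in E(J)$. By property 2, $B(J)$ has the same clique number as $J$.

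### 2.2 Amplification

Call a graph $F$ *$(a,\rho)$-Folkman* if it is $K_{a+1}$-free and $F[Z]\to K_a$ whenever $|Z|\ge\rho|F|$.

**Lemma 2.2.** *Let $a\ge2$ and $0<\rho\le1/2$. Let $F$ be $(a,1/2)$-Folkman, with chromatic number $\chi$. Then there is an $(a,\rho)$-Folkman graph $\Phi$ with*
$$\chi(\Phi)=O(\rho^{-3}\chi\log\chi)\qquad\text{and}\qquad|\Phi|\le(\chi/\rho)^{O(1)}|F|.$$

*Proof.* Let $n=|F|$, and let $V_1,\dots,V_\chi$ be the classes of a proper vertex-colouring of $F$. Apply Lemma 2.1 with $p=\chi$, $\delta=\rho/8$ and $D=\lceil2r/\delta^2\rceil$.

The vertex set of $\Phi$ is $P\times[n]$. For each line $\ell$ and each $x\in\ell_i\times[n]$, choose a label $\pi_\ell(x)\in V_i$ independently and uniformly. Join two vertices of $\ell\times[n]$ if their $\pi_\ell$-labels are adjacent in $F$.

Every clique lies over a single line, so $\Phi$ is $K_{a+1}$-free. The graph $\Phi$ is $r$-partite and has $r^3D^4n$ vertices, which gives the two stated bounds.

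Fix $Z\subseteq V(\Phi)$ of density at least $\rho$. Let $H$ be the set of points over which $Z$ has at least $\rho n/2$ vertices. Then $\mu_P(H)\ge\rho/2$. Hence at least $\delta|\mathcal L|\ge|P|$ lines are $H$-balanced and have $\mu_\ell(H)\ge\rho/4$. Over each class of such a line, $Z$ has at least $\delta t\cdot\rho n/2\ge4n$ vertices.

Consider one such line $\ell$. Any set of at least $n/2$ vertices of $F$ contains at least half of some $V_i$, so the $\pi_\ell$-labels of $Z$ miss it with probability at most $2^{-4n}$. Thus $Z$ receives fewer than $n/2$ distinct labels on $\ell$ with probability at most $2^{-3n}$. This happens on all these lines with probability at most $2^{-3n|P|}$.

There are at most $2^{n|P|}$ sets $Z$. We may therefore fix the labels so that every such $Z$ receives at least $n/2$ distinct labels on some line. Choosing one vertex for each label embeds in $\Phi[Z]$ an induced subgraph of $F$ of order at least $n/2$. Hence $\Phi[Z]\to K_a$. ∎

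### 2.3 Joining two cliques

The next lemma is a form of dependent random choice [10].

**Lemma 2.3.** *Let $U,U'$ be disjoint non-empty vertex sets in a graph $R$, with $|U|\le n$ and at least $\beta|U||U'|$ edges between them, where $\beta>0$. Let $a,b,h\ge1$ be integers, and put $\lambda=\frac12\beta^hn^{-a/h}$. If $R[U\cup U']$ is $K_{a+b}$-free, then $U$ has a $K_a$-free subset of size at least $\lambda|U|$, or $U'$ has a $K_b$-free subset of size at least $\lambda|U'|$.*

*Proof.* Choose $h$ independent uniform vertices of $U'$, and let $N$ be their common neighbourhood in $U$. By convexity, $\mathbb E\mu_U(N)\ge\beta^h$. So $\mu_U(N)\ge\beta^h/2\ge\lambda$ with probability at least $\beta^h/2$.

If the first conclusion fails, then each such $N$ contains a $K_a$. Some fixed $a$-clique $K\subseteq U$ therefore lies in $N$ with probability at least $\beta^h/(2n^a)$. The common neighbourhood of $K$ in $U'$ then has density at least $(\beta^h/(2n^a))^{1/h}\ge\lambda$, and it is $K_b$-free. ∎

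### 2.4 The polynomial lift

Let $q\ge3$ be prime, and let $\Pi$ be the set of polynomials in $\mathbb F_q[X]$ of degree at most 2. Let $B$ be a graph with $V(B)\subseteq\mathbb F_q$, and let $Y$ be a non-empty finite set.

The *lift of $B$ with fibre $Y$* has vertex set $V(B)\times\Pi\times Y$. Its edges, called *cross edges*, are given by
$$(u,\varphi,y)\sim(v,\psi,y')\iff uv\in E(B)\ \text{ and }\ \varphi(v)=\psi(u).$$
We use three properties.

**(L1)** If $(u,\varphi,y)$ and $(u,\varphi',y')$ are joined by cross edges to the same vertex over $v$, then $v$ is a root of $\varphi-\varphi'$.

**(L2)** Call the set $W(u,v,c)=\{(u,\varphi,y):\varphi(v)=c\}$ a *side*. The cross edges over $uv\in E(B)$ are partitioned into the $q$ complete bipartite graphs between $W(u,v,c)$ and $W(v,u,c)$, for $c\in\mathbb F_q$. All sides have size $q^2|Y|$.

**(L3)** Choose a uniform symmetric polynomial $\Theta(X,X')$ of degree at most 2 in each variable, and independent uniform elements $y_u\in Y$. The *random section* $\sigma(u)=(u,\Theta(u,\cdot),y_u)$ embeds $B$ in the lift. Each $\sigma(u)$ is a uniform vertex over $u$. For each $uv\in E(B)$, the pair $\sigma(u)\sigma(v)$ is a uniform cross edge over $uv$.

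Properties (L1) and (L2) are immediate. For (L3), record the values of $\Theta$ on $\{u,v,w\}^2$, where $w$ is a third field element. They form a uniform symmetric $3\times3$ matrix. Its first two rows determine $\Theta(u,\cdot)$ and $\Theta(v,\cdot)$, and are uniform subject to $\Theta(u,v)=\Theta(v,u)$.

## 3. From testers to Folkman graphs

**Proposition 3.1.** *There is an absolute constant $C_0$ such that the following holds. Let $k=a+b$, where $a\ge2$ and $b\in\{1,a\}$. Let $J$ be an $\eta$-tester for $K_k$ with $|J|\le2^k$ and $2^{-k}\le\eta\le1$. Let $\Phi$ be $(a,\rho^2)$-Folkman. Then there is a $K_{k+1}$-free graph $G$ with*
$$\chi(G)\le2^{O(k)}\chi(\Phi),\qquad|G|\le2^{O(k)}\chi(\Phi)^3|\Phi|,$$
*which is $(k,1/2)$-Folkman provided that, for some integer $h\ge1$,*
$$\rho\le2^{-C_0k}\,(2^{-13}\eta)^{h+1}\,|G|^{-k/h}.\tag{1}$$

*Proof.* **The construction.** Apply Lemma 2.1 with $p=|J|$, $\delta=1/16$ and $D=\lceil2^{15}r/\eta\rceil$, and put $B=B(J)$. Then $B$ is $K_{k+1}$-free, and $2|B|\le2^{C_0k}$ for an absolute constant $C_0$.

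Let $q$ be the least prime with $q\ge\max\{|B|,\chi(\Phi)\}$. Identify $V(B)$ with a subset of $\mathbb F_q$ and order it arbitrarily. Put $Y=V(\Phi)$, and fix a proper vertex-colouring $\kappa:Y\to\mathbb F_q$ of $\Phi$.

If $b=a$, let $N^+(u)=N_B(u)$. If $b=1$, let $N^+(u)=\{v\in N_B(u):v>u\}$. A pair $\{v,v'\}\subseteq N^+(u)$ is *admissible at $u$* if $v$ and $v'$ lie on different lines through $u$. Such $v,v'$ are non-adjacent in $B$, by Lemma 2.1(2).

Let $G$ be the lift of $B$ with fibre $Y$, together with the following *inner edges*. Join $(u,\varphi,y)$ to $(u,\varphi',y')$ if $yy'\in E(\Phi)$ and $\varphi-\varphi'$ is a non-zero scalar multiple of $(X-v)(X-v')$ for some pair $\{v,v'\}$ admissible at $u$.

We have $|G|=|B|q^3|Y|$, and $(u,\varphi,y)\mapsto(u,\kappa(y))$ is a proper vertex-colouring. This gives the two stated bounds.

**The clique number.** A clique with no inner edge projects injectively to a clique of $B$, so it has at most $k$ vertices.

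Suppose that a clique contains an inner edge over $u$, arising from $\{v,v'\}$. By (L1), the clique lies over $\{u,v,v'\}$. Since $v$ and $v'$ are non-adjacent, it lies over at most two vertices of $B$. Over each of them it projects injectively to a clique of $\Phi$, so it has at most $a$ vertices there. This settles the case $b=a$.

Now let $b=1$, and suppose that the clique lies over exactly two vertices $u_1<u_2$. An inner edge over $u_2$ would have $u_1$ as a root by (L1), which is impossible as $u_1\notin N^+(u_2)$. So the clique has at most $a+1$ vertices. Thus $G$ is $K_{k+1}$-free.

**The Ramsey property.** Assume (1). Suppose that $Z\subseteq V(G)$ has density at least $1/2$ and that $G[Z]$ is coloured with no monochromatic $K_k$. Colour the other edges of $G$ arbitrarily.

*Step 1: assigning colours to vertices.* Let $\{v,v'\}$ be admissible at $u$. The sets
$$\{(u,\ \varphi+\kappa(y)(X-v)(X-v'),\ y):y\in Y\},\qquad\varphi\in\Pi,$$
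partition the vertices over $u$ into copies of $\Phi$. Each copy lies in a single side $W(u,v,c)$ and in a single side $W(u,v',c')$.

From each copy, repeatedly remove a set of at least $\rho|Y|$ vertices containing no red $K_a$, for as long as this is possible. Call the union of the removed sets the *blue part* of the copy, and the remainder its *red part*.

Any set of at least $\rho|Y|$ vertices in the red part contains a red $K_a$. Any set of at least $\rho|Y|$ vertices in the blue part meets one of the at most $1/\rho$ removed sets in at least $\rho^2|Y|$ vertices. It therefore contains a blue $K_a$.

Let $x$ be a vertex over $u$, and let $v\in N^+(u)$. Say that $x$ is *red towards $v$* if, for some admissible pair $\{v,v'\}$, it lies in the red part of its copy. Define *blue towards $v$* in the same way. If $v\in N_B(u)\setminus N^+(u)$, declare $x$ to be both red and blue towards $v$.

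By pigeonholing over $v'$, and then over the copies that partition a side, we obtain the following, together with its blue analogue.

> (∗) Let $v\in N^+(u)$. Every subset of $W(u,v,c)$ that has density at least $|B|\rho$ and consists of vertices red towards $v$ contains a red $K_a$.

Suppose that $x$ is not red towards $v$ and not blue towards $v'$. Then $v,v'\in N^+(u)$, and they cannot form an admissible pair, so they lie on the same line through $u$. Hence either $x$ is blue towards all neighbours of $u$, or it is red towards all neighbours of $u$ outside a single line.

In either case, $x$ has one colour towards all neighbours outside some line $\ell(x)$. By the symmetry of the colours, we may assume that this colour is red for every $x$ in a set $Z'\subseteq Z$ with $|Z'|\ge|G|/4$.

*Step 2: few cross edges are red.* Put $\eta'=2^{-13}\eta$. Fix $uv\in E(B)$ with $u<v$, and fix $c\in\mathbb F_q$. Write $W=W(u,v,c)$ and $W'=W(v,u,c)$. Let $U$ be the set of vertices of $Z\cap W$ that are red towards $v$, and let $U'$ be the set of vertices of $Z\cap W'$ that are red towards $u$. We claim that
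$$e_{\rm red}(U,U')\le\eta'|W||W'|.\tag{2}$$

Otherwise $U$ and $U'$ have density at least $\eta'$ in their sides, and the red density between them is at least $\eta'$. Lemma 2.3 gives a subset of $U$ with no red $K_a$, or a subset of $U'$ with no red $K_b$. By (1), its density in its side is at least
$$\tfrac12(\eta')^{h+1}|G|^{-k/h}\ge|B|\rho.$$
A subset of $U$ is ruled out by (∗). A subset of $U'$ is ruled out by (∗) if $b=a$, and by being non-empty if $b=1$. This proves (2).

*Step 3: applying the tester.* Independently choose a random section $\sigma$, a uniform line $\ell$ and a uniform test edge $ij$ of $J$. Then choose $u\in\ell_i$ and $v\in\ell_j$ uniformly and independently. Let $\mathcal R$ be the event that $\sigma(u),\sigma(v)\in Z'$ and the edge between them is red.

If $\mathcal R$ holds, then either this edge is counted in (2), or $\ell=\ell(\sigma(u))$, or $\ell=\ell(\sigma(v))$. The first event has probability at most $\eta'$, by (L2) and (L3). Given $\sigma$ and $ij$, the pair $(\ell,u)$ is uniform among $t|\mathcal L|$ possibilities, of which at most $|P|$ have $\ell=\ell(\sigma(u))$. The same holds for $v$. Hence
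$$\mathbb P(\mathcal R)\le\eta'+2r/D<2^{-12}\eta.\tag{3}$$

Now put $Z_\sigma=\{w\in P:\sigma(w)\in Z'\}$. Since $\mathbb E\mu_\ell(Z_\sigma)\ge1/4$, we have $\mu_\ell(Z_\sigma)\ge1/8$ with probability at least $1/8$. By Lemma 2.1(3), with probability at least $1/16$ the set $Z_\sigma$ has density at least $1/16$ in every class of $\ell$.

Condition on such $\sigma$ and $\ell$. Every choice of one point of $Z_\sigma$ from each class gives, through $\sigma$, a copy of $J$ in $G[Z]$. At least an $\eta$-fraction of its test edges are red. Averaging over these choices shows that $\mathcal R$ has conditional probability at least $\eta/16^2$. Therefore $\mathbb P(\mathcal R)\ge2^{-12}\eta$, contradicting (3). ∎

The following proposition is proved in Section 4.

**Proposition 3.2.** *For all sufficiently large $k$, there is a $\lceil\log k\rceil^{-41}$-tester for $K_k$ with at most $2^k$ vertices.*

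*Proof of Theorem 1.1.* Fix $k_0\ge8$ such that, for $k\ge k_0$, Proposition 3.2 applies and $\eta:=\lceil\log k\rceil^{-41}\ge2^{-k}$. Put $w(k)=k\log\log k$. Let $c_k=3$ for even $k$ and $c_k=4$ for odd $k$.

We show by induction that, for every $k\ge3$, there is a $(k,1/2)$-Folkman graph $F_k$ with
$$\log\chi(F_k)\le c_kMw(k),\qquad\log|F_k|\le c_kKMw(k).\tag{4}$$
Here $K$ is an absolute positive integer identified below, and $M$ is sufficiently large in terms of $K$ and $k_0$.

For $k<k_0$, Folkman's theorem gives a $K_{k+1}$-free graph $F$ with $F\to K_k$. Form $B(F)$ with $\delta=1/8$. Every set containing at least half of the points meets all classes of some line, so $B(F)$ is $(k,1/2)$-Folkman. These finitely many graphs satisfy (4) when $M$ is large.

Let $k\ge k_0$ and write $w=w(k)$. Put $a=k/2$ if $k$ is even, and $a=k-1$ if $k$ is odd. In both cases
$$c_aw(a)\le(c_k-1)w.\tag{5}$$
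Set $\rho=2^{-Mw/8}$. Lemma 2.2 turns $F_a$ into an $(a,\rho^2)$-Folkman graph $\Phi$. Let $G$ be given by Proposition 3.1. For large $M$,
$$\log\chi(G)\le\log\chi(F_a)+\tfrac34Mw+\log(3Mw)+O(k)\le\log\chi(F_a)+Mw.$$
Also
$$\log|G|\le\log|F_a|+O\big(k+\log\chi(F_a)+\log(1/\rho)\big)\le\log|F_a|+KMw,$$
where $K$ is absolute and does not depend on $M$. By (5), $G$ satisfies (4).

It remains to check (1). Take $h=64Kk$. Since $\log|G|\le4KMw$,
$$C_0k+(h+1)\log(2^{13}/\eta)+\frac kh\log|G|\le O(Kw)+\frac{Mw}{16}\le\frac{Mw}8 .$$
So (1) holds, and we may take $F_k=G$. ∎

## 4. Constructing the tester

Throughout this section $k\ge3$ and $\beta=1/(8k^2)$.

Our aim is a $K_{k+1}$-free graph with many vertex sets of clique number at most $s$, where $s$ is about $k/(\log k)^{13}$. In any colouring with no red $K_k$, most of these sets should be full of blue copies of $K_s$. The tester will be obtained by joining such sets together.

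### 4.1 Triangle-free sets with many blue edges

For a vertex set $Z$ in a coloured graph, define its *surplus* by
$$\operatorname{sp}(Z)=e_{\rm blue}(Z)-\beta e(Z).$$

**Lemma 4.1.** *Let $0<\tau\le1/k$. There are a $K_{k+1}$-free graph $T$, a number $d>0$, and a non-empty multiset $\mathcal S$ of non-empty vertex sets of equal size, with $|T|,|\mathcal S|\le\tau^{-O(1)}$, such that:*

1. *For each $S\in\mathcal S$, the graph $T[S]$ is triangle-free and has maximum degree at most $d$.*
2. *In every colouring of $T$ with no red $K_k$, all but at most a $\tau$-fraction of the sets $S\in\mathcal S$ satisfy*
$$\operatorname{sp}(Z)\ge d|S|\big(\beta\mu_S(Z)^2-\tau\big)\quad\text{for all }Z\subseteq S.\tag{6}$$

*Proof.* Apply Lemma 2.1 with $p=k$, $\delta=\tau/4$ and $D=D_0^3$. Here $D_0=2\lceil\tau^{-C_1}\rceil$, and $C_1$ is a sufficiently large absolute constant. Note that $r\le\tau^{-O(1)}$, independently of $C_1$. Put
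$$T=B(K_k),\qquad\theta=D_0^{-2},\qquad d=2\theta Dr.$$
Fix a colouring of $T$ with no red $K_k$.

*The whole graph.* Let $Z\subseteq P$. If a line has at least $N$ points of $Z$ in each class, then it contains at least $N^2$ blue edges inside $Z$. Indeed, choose exactly $N$ points from each class. Each of the $N^k$ transversals contains a blue edge, and each edge lies in $N^{k-2}$ transversals. (This is the observation of [12] used in [1].)

A $Z$-balanced line therefore contains at least $(\mu_\ell(Z)^2-2\delta)r^2/k^2$ blue edges inside $Z$. Every line contains at most $\mu_\ell(Z)^2r^2/2$ edges inside $Z$. So a balanced line contributes at least $r^2(\mu_\ell(Z)^2/(2k^2)-2\delta)$ to $\operatorname{sp}(Z)$, and any line contributes at least $r^2(\mu_\ell(Z)^2/(2k^2)-1)$. Summing over the lines and using convexity,
$$\operatorname{sp}(Z)\ge Dr|P|\Big(\frac{\mu_P(Z)^2}{2k^2}-3\delta\Big).\tag{7}$$

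*Subsampling.* Put $w_{uv}=1-\beta$ on blue edges and $w_{uv}=-\beta$ on red edges. Define
$$\Psi(z,x)=\frac1{Dr|P|}\sum_{uv\in E(T)}w_{uv}z_uz_v-\frac{x}{k^2|P|}\sum_{u\in P}z_u+\frac{x^2}{2k^2}.$$
For $\xi\in[0,\infty)^P$, let $\Lambda(\xi)$ be the minimum of $\Psi((\xi_uz_u)_u,x)$ over $z\in\{0,1\}^P$ and $x\in[0,1]$. By (7) and completing the square, $\Lambda(\mathbf 1)\ge-3\delta$.

Let $S_0$ contain each point independently with probability $\theta$, and put $\xi=\theta^{-1}\mathbf 1_{S_0}$. We claim that
$$\mathbb E|\Lambda(\xi)-\Lambda(\mathbf 1)|\le8/\sqrt{D\theta}=8/\sqrt{D_0}.\tag{8}$$

Let $\xi^{(i)}$ equal $\xi$ on $P_1\cup\dots\cup P_i$ and $1$ elsewhere. For $u\in P_i$, put
$$g_u(z,x)=\frac1{Dr}\sum_{v\sim u}w_{uv}\xi_v^{(i-1)}z_v-\frac x{k^2}.$$
Since $P_i$ is independent in $T$, we can minimise over its coordinates separately once $x$ and the other coordinates are fixed. This gives
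$$|\Lambda(\xi^{(i)})-\Lambda(\xi^{(i-1)})|\le\frac1{|P|}\sup_{z,x}\Big|\sum_{u\in P_i}(\xi_u-1)\min\{0,g_u(z,x)\}\Big|.$$

Condition on $\xi^{(i-1)}$, and note that $\xi_u\min\{0,g_u\}=\min\{0,\xi_ug_u\}$. By symmetrisation and contraction, the expectation of the supremum is at most $4\,\mathbb E\sup_{z,x}|\sum_{u\in P_i}\omega_u\xi_ug_u|$. Moreover,
$$\sup_{z,x}\Big|\sum_{u\in P_i}\omega_u\xi_ug_u\Big|\le\Big|\sum_{u\in P_i}\omega_u\xi_u\Big|+\frac1{Dr}\sum_{v\notin P_i}\xi^{(i-1)}_v\Big|\sum_{u\in P_i,\,u\sim v}\omega_u\xi_uw_{uv}\Big|.$$

We have $\mathbb E\xi_u=1$ and $\mathbb E\xi_u^2=1/\theta$. Each $v$ has at most $D$ neighbours in $P_i$, and $|P_i|\ge D$. By Cauchy–Schwarz, the right-hand side has unconditional expectation at most
$$\sqrt{|P_i|/\theta}+\frac{|P|}{Dr}\sqrt{D/\theta}\le\frac{2|P|}{r\sqrt{D\theta}}.$$
Summing over $i\in[r]$ proves (8). By Markov's inequality, $\Lambda(\xi)\ge-4\delta=-\tau$ except with probability at most $8/(\delta\sqrt{D_0})\le\tau/4$.

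*Cleaning.* Delete from $S_0$ every point that lies in a triangle of $T[S_0]$ or has degree greater than $d$ there. In $T$, each point lies in at most $Dr^2$ triangles and has at most $Dr$ neighbours. By a union bound and Chebyshev's inequality, a point of $S_0$ is deleted with conditional probability at most
$$Dr^2\theta^2+\frac1{\theta Dr}\le\frac{2r^2}{D_0}.$$
So, with probability at least $1/2$, at least $\theta|P|/2$ points remain. Condition on this event, and let $S$ consist of the first $\theta|P|/2$ remaining points in a fixed order. This number is an integer.

The distribution of $S$ does not depend on the colouring, property 1 always holds, and $d|S|=\theta^2Dr|P|$. For $Z\subseteq S$, take $z=\mathbf 1_Z$ and $x=\mu_S(Z)/2=|Z|/(\theta|P|)$. Then
$$\Lambda(\xi)\le\frac{\operatorname{sp}(Z)}{d|S|}-\beta\mu_S(Z)^2.$$
Hence, for our fixed colouring, (6) fails with probability at most $\tau/2$.

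Finally, let $\mathcal S$ consist of $\lceil2|P|^2/\tau^2\rceil$ independent copies of $S$. By Hoeffding's inequality, property 2 fails for a given colouring with probability at most $e^{-|P|^2}$. A union bound over the colourings finishes the proof. ∎

### 4.2 Doubling blue cliques

A vertex set $U$ in a coloured graph is *$(j,\varepsilon)$-rich* if every subset of $U$ of size at least $\varepsilon|U|$ contains a blue $K_j$.

An *$(s,\varepsilon,\delta)$-system* consists of graphs $\Phi_1\subseteq\dots\subseteq\Phi_s$ on a common vertex set $Y$, and a non-empty multiset $\mathcal A$ of non-empty subsets of $Y$ of equal size, such that:

* **(S1)** $\Phi_s$ is $K_{k+1}$-free.
* **(S2)** $\Phi_j[A]$ is $K_{j+1}$-free for all $j\le s$ and $A\in\mathcal A$.
* **(S3)** For each $j\le s$ and each colouring of $\Phi_j$ with no red $K_k$, all but at most a $\delta$-fraction of the sets in $\mathcal A$ are $(j,\varepsilon)$-rich.

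A single vertex gives a $(1,\varepsilon,\delta)$-system for all $\varepsilon,\delta>0$.

**Lemma 4.2.** *Suppose that we have an $(s,\varepsilon,\delta)$-system with $2s\le k$ and $0<\varepsilon\le1$. Let $T,\mathcal S$ be given by Lemma 4.1 with $\tau\le\delta$. Let $q\ge\max\{|T|,\chi(\Phi_s),|\mathcal A|\}$ be prime, let $n\ge q^4|T||Y|$, and let $h\ge1$ be an integer. Put*
$$\lambda=\tfrac12\beta^hn^{-s/h},\qquad\varepsilon'=\frac{4\varepsilon}{\beta\lambda}.$$
*Then there is a $(2s,\varepsilon',\delta/\varepsilon^3)$-system with*
$$|Y'|=q^4|T||Y|,\qquad\chi(\Phi'_{2s})\le|T|\chi(\Phi_s),\qquad|\mathcal A'|=|\mathcal S||\mathcal A|.$$

*Proof.* **The construction.** Identify $V(T)$ with an ordered subset of $\mathbb F_q$. Write $\mathcal A=(A_\alpha)_{\alpha\in I}$ with $I\subseteq\mathbb F_q$. Fix a proper vertex-colouring $\kappa:Y\to\mathbb F_q$ of $\Phi_s$. Put
$$Y'=\mathbb F_q\times V(T)\times\Pi\times Y,$$
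and let $\mathcal A'$ consist of the sets
$$A'_{\alpha,S}=\mathbb F_q\times S\times\Pi\times A_\alpha,\qquad\alpha\in I,\ S\in\mathcal S.$$
A *block* is a subset of $Y'$ obtained by fixing the first two coordinates.

Let $\Phi'_1$ be edgeless. For $2\le j\le2s$, put $j(u,v)=\lfloor j/2\rfloor$ if $u<v$, and $j(u,v)=\lceil j/2\rceil$ if $u>v$. The graph $\Phi'_j$ has two kinds of edges.

* *Cross edges.* For each $\gamma\in\mathbb F_q$ and $\alpha\in I$, place the lift of $T$ with fibre $A_\alpha$ on the *sheet*
$$\{(\gamma+\alpha u,u,\varphi,y):u\in V(T),\ \varphi\in\Pi,\ y\in A_\alpha\}.$$
* *Inner edges.* Join $(\gamma,u,\varphi,y)$ to $(\gamma,u,\varphi',y')$ if, for some $v\in N_T(u)$, the difference $\varphi-\varphi'$ is a non-zero scalar multiple of $X-v$ and $yy'\in E(\Phi_{j(u,v)})$.

The graphs $\Phi'_j$ are nested, and $(u,\kappa(y))$ gives a proper vertex-colouring of them. This proves the three size statements. Note that two distinct blocks are both met by at most one sheet.

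**Cliques.** Let $j\ge2$. A clique of $\Phi_j'$ with no inner edge projects injectively to a clique of $T$. So it has at most $k$ vertices, and at most 2 if it lies in some $A'_{\alpha,S}$.

Suppose that a clique contains an inner edge with root $v$. By (L1), its vertices in other blocks all lie over $v$. Distinct blocks over $v$ are non-adjacent, so the clique meets at most two blocks.

If it meets one block, it projects injectively to a clique of $\Phi_{\lceil j/2\rceil}$. So it has at most $k$ vertices, and at most $\lceil j/2\rceil$ if it lies in some $A'_{\alpha,S}$.

If it meets two blocks, over $u$ and $v$, then it lies in a single sheet $(\gamma,\alpha)$. By (L1), its inner edges over $u$ have root $v$, and those over $v$ have root $u$. Its two parts therefore project to cliques of $\Phi_{j(u,v)}[A_\alpha]$ and $\Phi_{j(v,u)}[A_\alpha]$. So it has at most $j\le k$ vertices. This proves (S1) and (S2).

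**Most sides are rich.** Property (S3) is trivial for $j=1$. Fix $j\ge2$ and a colouring of $\Phi'_j$ with no red $K_k$. Call a side $W(u,v,c)$ of a sheet *poor* if it is not $(j(u,v),2\varepsilon)$-rich. We claim that, for fixed $u,v,c$ and a uniformly random sheet $(\gamma,\alpha)$,
$$\mathbb P\big(W(u,v,c)\text{ is poor}\big)\le\delta/\varepsilon.\tag{9}$$

Condition on $\gamma_0=\gamma+\alpha u$. Then $\alpha$ remains uniform. For each $\varphi$ with $\varphi(v)=c$, the map
$$y\mapsto(\gamma_0,\ u,\ \varphi+\kappa(y)(X-v),\ y)$$
embeds $\Phi_{j(u,v)}$ in $\Phi'_j$. The images of $A_\alpha$ under these maps partition the side.

By (S3), each image fails to be $(j(u,v),\varepsilon)$-rich with probability at most $\delta$. So, except with probability at most $\delta/\varepsilon$, at most an $\varepsilon$-fraction of the images fail. In that case, every subset of density at least $2\varepsilon$ in the side has density at least $\varepsilon$ in a rich image. This proves (9).

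**Most new sets are rich.** If $A'_{\alpha,S}$ is not $(j,\varepsilon')$-rich, choose a subset $Z_{\alpha,S}$ of density at least $\varepsilon'$ with no blue $K_j$. Otherwise put $Z_{\alpha,S}=\varnothing$. Let $\zeta$ be the density of $Z_{\alpha,S}$ in $A'_{\alpha,S}$.

Choose $\gamma,\alpha,S$ independently and uniformly, and choose a random section $\sigma$ of the sheet $(\gamma,\alpha)$. Colour $T$ by pulling back along $\sigma$, and put
$$Z_\sigma=\{u\in S:\sigma(u)\in Z_{\alpha,S}\}.$$

The colouring of $T$ has no red $K_k$ and is independent of $S$. So (6) holds with probability at least $1-\tau$. When it fails, we still have $\operatorname{sp}(Z_\sigma)/(d|S|)\ge-\beta/2\ge\beta\mu_S(Z_\sigma)^2-1$. Also $\mathbb E[\mu_S(Z_\sigma)\mid\alpha,S]=\zeta$. By Jensen's inequality,
$$\frac{\mathbb E\operatorname{sp}(Z_\sigma)}{d|S|}\ge\beta\,\mathbb E\zeta^2-2\tau.\tag{10}$$

For an upper bound, fix $\gamma,\alpha,S$ and write $Z=Z_{\alpha,S}$. By (L2) and (L3), the expected contribution of an edge $uv$ of $T[S]$ to $\operatorname{sp}(Z_\sigma)$ is the average over $c\in\mathbb F_q$ of
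$$\frac{e_{\rm blue}(Z\cap W,Z\cap W')}{|W||W'|}-\beta zz'.\tag{11}$$
Here $W=W(u,v,c)$ and $W'=W(v,u,c)$ are sides of the sheet, $z=\mu_W(Z)$ and $z'=\mu_{W'}(Z)$.

The quantity (11) is at most $zz'\le1$. If it is positive and neither side is poor, then Lemma 2.3, applied to the blue graph, gives $\min\{z,z'\}<2\varepsilon/\lambda$. So, whenever neither side is poor, (11) is at most $(2\varepsilon/\lambda)(z+z')$.

Now sum over the edges of $T[S]$, which has maximum degree at most $d$, and take expectations. Using (9), we obtain
$$\frac{\mathbb E\operatorname{sp}(Z_\sigma)}{d|S|}\le\frac{2\varepsilon}\lambda\,\mathbb E\zeta+\frac\delta\varepsilon.$$
Since $2\varepsilon/\lambda=\beta\varepsilon'/2$, comparison with (10) gives
$$\mathbb E\big[\beta\zeta(\zeta-\varepsilon'/2)\big]\le2\tau+\delta/\varepsilon\le3\delta/\varepsilon.$$
The random variable on the left is zero if $A'_{\alpha,S}$ is rich. Otherwise it is at least $\beta(\varepsilon')^2/2\ge8\varepsilon^2$. So at most a $\delta/\varepsilon^3$-fraction of the new sets fail to be rich. ∎

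### 4.3 Joining many cliques

**Lemma 4.3.** *Let $m\ge2$ and $h\ge4m$ be integers, and let $0<\eta\le1/(8m^3)$. Put*
$$\Delta=4\eta m^2h,\qquad Q=(mh+1)^\Delta.$$
*Let $U_1,\dots,U_m$ be disjoint sets of equal size at most $n$ in a coloured graph. Suppose that all edges between distinct sets are present, and that at most an $\eta$-fraction of them are red. Suppose also that $U_i$ is $(s_i,\varepsilon)$-rich, where the $s_i$ are positive integers with sum $k$ and*
$$0<\varepsilon\le(8Q)^{-2}n^{-4k/h}.$$
*Then there is a blue $K_k$.*

*Proof.* For each index $(i,l)\in[m]\times[h]$, sample a uniform vertex of $U_i$, independently. A *red pair* is a pair of indices in different parts whose samples are joined in red. Put $E=\eta m^2h^2=\Delta h/4$.

For $i=0,\dots,m$, we construct a blue clique $C_i\subseteq U_1\cup\dots\cup U_i$ of size $s_1+\dots+s_i$, and a set $I_i\subseteq\{i+1,\dots,m\}\times[h]$ omitting at most $i\Delta$ indices. Let $\mathcal E_i$ be the event that $I_i$ contains at most $E$ red pairs, and that all samples indexed by $I_i$ are joined in blue to all of $C_i$. We maintain
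$$\mathbb P(\mathcal E_i)\ge p_i:=\tfrac12(2Q)^{-i}n^{-(s_1+\dots+s_i)}.$$
For $i=0$, take $C_0=\varnothing$ and $I_0=[m]\times[h]$. The bound holds by Markov's inequality.

Suppose that stage $i-1$ is complete. Write $I_{i-1}=I\sqcup I'$, where $I$ consists of the indices in part $i$. Since $m\Delta\le h/2$, we have $h/2\le|I|\le h$.

For an outcome $\mathbf y$ of the samples indexed by $I'$, let $Z(\mathbf y)$ be the set of vertices of $U_i$ that are joined in blue to all of $C_{i-1}$, and in red to at most $\Delta$ entries of $\mathbf y$. If $\mathcal E_{i-1}$ holds, then at least $|I|-E/\Delta\ge h/4$ samples indexed by $I$ lie in $Z(\mathbf y)$. Hence
$$\mathbb P(\mathcal E_{i-1}\mid\mathbf y)\le2^h\mu_{U_i}(Z(\mathbf y))^{h/4}.$$

Call $\mathbf y$ *useful* if this conditional probability is at least $p_{i-1}/2$. The useful outcomes have total probability at least $p_{i-1}/2$. Since $p_{i-1}/2\ge(4Q)^{-m}n^{-k}$ and $h\ge4m$, every useful $\mathbf y$ satisfies
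$$\mu_{U_i}(Z(\mathbf y))\ge\tfrac1{16}(p_{i-1}/2)^{4/h}\ge\frac{n^{-4k/h}}{64Q}\ge Q\varepsilon.$$

There are at most $Q$ subsets of $I'$ of size at most $\Delta$. So at least $\varepsilon|U_i|$ vertices of $Z(\mathbf y)$ are joined in red to exactly the same set $R(\mathbf y)\subseteq I'$ of indices. By richness, these vertices contain a blue $s_i$-clique $K(\mathbf y)$.

There are at most $Qn^{s_i}$ possible pairs $(R(\mathbf y),K(\mathbf y))$. Thus one pair $(R,K)$ occurs for a set of useful outcomes of total probability at least $p_i$. Put $C_i=C_{i-1}\cup K$ and $I_i=I'\setminus R$. Each of those outcomes satisfies $\mathcal E_i$, which completes the induction. The clique $C_m$ is a blue $K_k$. ∎

### 4.4 Proof of Proposition 3.2

Let $k$ be sufficiently large, and put
$$L=\lceil\log k\rceil,\qquad m=L^{13},\qquad\varepsilon_0=2^{-2k/L^4},\qquad\tau=\varepsilon_0^{4L}.$$
Lemma 4.1 gives $T$ and $\mathcal S$ with $|T|,|\mathcal S|\le2^{O(k/L^3)}$.

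Start with the one-vertex $(1,\varepsilon_0,\tau)$-system. As long as $s\le k/m$, apply Lemma 4.2 with these $T,\mathcal S$ and the least permitted prime $q$. There are at most $L$ applications. Throughout the process,
$$\chi(\Phi_s),\ |\mathcal A|,\ q\le2^{O(k/L^2)},\qquad|Y|\le2^{O(k/L)}.$$

We may therefore take $n=2^k$ and $h=\lceil k/L^7\rceil$ in every application. Each application multiplies $\varepsilon$ by
$$8\beta^{-h-1}2^{ks/h}\le2^{O(k/L^6)},$$
and multiplies $\delta$ by at most $\varepsilon_0^{-3}$. We finish with an $(s,\varepsilon,\delta)$-system in which
$$s>k/m,\qquad\varepsilon\le\varepsilon_02^{O(k/L^5)}\le2^{-k/L^4},\qquad\delta\le\varepsilon_0^L\le\frac1{2m}.$$

Write $k=s_1+\dots+s_m$ with $1\le s_i\le s$. Let $q$ now be the least prime exceeding $\max\{m,|\mathcal A|\}$, and write $\mathcal A=(A_\alpha)_{\alpha\in I}$ with $I\subseteq\mathbb F_q$.

The tester $J$ has vertex set $\mathbb F_q\times[m]\times Y$, so $|J|\le2^{O(k/L)}\le2^k$. Place a copy of $\Phi_{s_i}$ on each block $\{(\gamma,i)\}\times Y$. For each $\gamma\in\mathbb F_q$ and $\alpha\in I$, add the complete $m$-partite graph with parts
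$$U_i=\{(\gamma+\alpha i,i)\}\times A_\alpha,\qquad i\in[m].$$
The edges of these $m$-partite graphs are the test edges. Two distinct blocks determine at most one pair $(\gamma,\alpha)$, so the $m$-partite graphs are edge-disjoint. They all have the same number of edges.

A clique inside a block has at most $k$ vertices, by (S1). A clique meeting several blocks meets at most one block for each $i$. Its intersection with that block lies in a single $A_\alpha$, where $\alpha$ is determined by any other block that it meets. By (S2), the clique has at most $\sum_i s_i=k$ vertices. So $J$ is $K_{k+1}$-free.

Colour $J$ with no monochromatic $K_k$, and choose $(\gamma,\alpha)$ uniformly. For each $i$, the element $\gamma+\alpha i$ is independent of $\alpha$. By (S3), with probability at least $1-m\delta\ge1/2$, every $U_i$ is $(s_i,\varepsilon)$-rich.

Apply Lemma 4.3 with $\eta=L^{-40}$, $h=kL^5$ and $n=2^k$. Then $\eta\le1/(8m^3)$, $\Delta=4k/L^9$ and $\log Q=O(k/L^8)$. Hence
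$$(8Q)^{-2}n^{-4k/h}\ge2^{-O(k/L^5)}\ge\varepsilon.$$
Since there is no blue $K_k$, whenever all the $U_i$ are rich, more than an $L^{-40}$-fraction of the edges between them are red. So the fraction of test edges that are red is at least $L^{-40}/2\ge L^{-41}$. This proves Proposition 3.2 and completes the proof of Theorem 1.1. ∎

## 5. Concluding remarks

The factor $\log\log k$ enters only through $\log(1/\eta)$ in condition (1). If there are $\eta$-testers on $2^{O(k)}$ vertices with $\eta$ an absolute constant, then the argument of Section 3, with $w(k)=k$ and adjusted constants, gives $f(k)\le2^{O(k)}$. Conversely, a Folkman graph is vacuously a 1-tester. So the conjecture of Conlon, Fox and Sudakov is equivalent to the existence of such testers.

Our proof uses that there are only two colours. It would be interesting to prove a bound $2^{k^{1+o(1)}}$ for every fixed number of colours.
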